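\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Col}{\mathcal{C}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[A sharp criterion for asymptotically flat extensions]{A sharp criterion for asymptotically flat 3-metrics with prescribed scalar curvature and inner boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The parabolic constructions of Bartnik and Lin produce asymptotically flat 3-metrics of prescribed scalar curvature when the mean curvature of the inner boundary exceeds a certain constant. We determine exactly when such a restriction is needed. Let $\gamma$ be a metric on the 2-sphere and $\lambda_1$ the first eigenvalue of $-\Delta_\gamma+K_\gamma$. If $\lambda_1\geq0$, every positive mean curvature and every decaying scalar curvature are realized by a metric with a mean convex foliation. If $\lambda_1<0$ and the mean curvature is small, every asymptotically flat extension of nonnegative scalar curvature contains a minimal surface enclosing the boundary. In particular, Bartnik's conjectures on the existence of horizon-free extensions and of static vacuum extensions are false.
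\end{abstract}

\maketitle

\section{Introduction}

A time-symmetric initial data set for Einstein's equations is a Riemannian 3-manifold $(N,\bar g)$ whose scalar curvature $\bar R$ is $16\pi$ times the energy density. Solving the constraints therefore means prescribing $\bar R$. Let $\Sigma$ be the 2-sphere and $N=[1,\infty)\times\Sigma$, and identify $\Sigma$ with $\partial N$. The \emph{Bartnik data} of $\bar g$ are the induced metric $\gamma$ on $\Sigma$ and the mean curvature $H$ of $\Sigma$ for the normal pointing into $N$. The sign is such that $H=2$ for the exterior of the Euclidean unit ball. All metrics are smooth up to the boundary.

Bartnik \cite{Bar93} found that, for metrics foliated by round spheres, prescribing $\bar R$ is a parabolic problem for the lapse $u$. Other foliations were used by Shi and Tam \cite{ST02}, Smith and Weinstein \cite{SW04}, and Smith \cite{Smi09}. Lin \cite[Theorems 1 and 3]{Lin12} treated conformally round foliations and the foliation $\bar g=u^2dt^2+t^2g(t)$, where $g(t)$ is the modified Ricci flow starting at a metric $\gamma$ of area $4\pi$. In the latter case $\bar R$ is assumed to satisfy
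\begin{equation}\label{decay}
\int_1^\infty t^2|\bar R|^*\,dt<\infty,\qquad \|t^2\bar R\|_{\alpha,[t,4t]}\leq \frac Ct .
\end{equation}
Here $\xi^*(t)$ and $\xi_*(t)$ are the maximum and minimum of $\xi(t,\cdot)$, and the norm is the dilation invariant parabolic H\"older norm. Lin obtains an asymptotically flat metric with data $(\gamma,H)$ whenever $H>2\sqrt{K_0}$, where
\begin{equation}\label{K0}
K_0=\sup_{t\geq1}\Big\{-\int_1^t\Big(K_{g(\tau)}-\frac{\tau^2}{2}\bar R\Big)_*\exp\Big(\int_1^\tau\frac{s}{2}\big(|M|^*\big)^2ds\Big)d\tau\Big\},
\end{equation}
$K$ denotes Gauss curvature, and $M=\frac12\partial_tg$. In Lin's Theorem 1 the initial lapse is restricted in the same way. Already for $\bar R=0$, the constant $K_0$ is positive as soon as $K_\gamma$ is negative somewhere.

Later work brought in the first eigenvalue $\lambda_1(\gamma)$ of $-\Delta_\gamma+K_\gamma$. For $H=0$, Mantoulidis and Schoen \cite{MS15} constructed extensions with $\bar R\geq0$, outermost minimal boundary and almost optimal mass when $\lambda_1(\gamma)>0$. Chau and Martens \cite{CM20} added the case $\lambda_1(\gamma)=0$, and Miao and Xie \cite{MX19} made such extensions scalar flat when $K_\gamma>0$. Recently Chau and Han \cite{CH26} showed that if $\lambda_1(\gamma)\geq0$, then for every $H>0$ there is an extension with $\bar R\geq0$ foliated by mean convex spheres. These results do not say what happens when $\lambda_1(\gamma)<0$ and $H>0$ is small.

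This question is part of the extension problem for Bartnik's quasi-local mass \cite{Bar89,Bar02}. A \emph{horizon} in $(N,\bar g)$ will mean a closed embedded minimal surface in the interior of $N$ that separates $\Sigma$ from infinity. In the formulation of Anderson and Jauregui \cite[Conjectures I and III]{AJ19}, Bartnik conjectured the following.
\begin{itemize}
\item \emph{Extension conjecture.} If $(\gamma,H)$, with $H>0$, bounds a 3-ball of nonnegative scalar curvature, then $N$ carries a horizon-free asymptotically flat metric with $\bar R\geq0$, boundary metric $\gamma$, and boundary mean curvature at most $H$.
\item \emph{Static extension conjecture.} All data $(\gamma,H)$ with $H>0$ are induced by a unique asymptotically flat static vacuum metric on $N$ with positive potential.
\end{itemize}
Anderson and Jauregui disproved a third conjecture, that the infimum defining the mass is always attained. Static extensions exist for many data close to Euclidean data \cite{AH22}. On the other hand, if $\gamma$ is not round and $H$ is small, there is no static extension whose boundary is outer-minimizing \cite[Proposition 3.1]{And19}. Whether the last hypothesis can be dropped is posed in \cite{And19} as an open problem. We know of no earlier counterexample to the extension conjecture, or to the existence of static extensions.

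In this paper we show that the sign of $\lambda_1(\gamma)$ decides whether a lower bound for $H$ is needed. We call $\bar g$ \emph{asymptotically flat} if $|\bar g_{ab}-\delta_{ab}|+|x||\partial\bar g_{ab}|\to0$ in some coordinates at infinity. This is weaker than the usual definitions; the metrics we construct decay like $|x|^{-1}$. For a bounded set $E\subset N$ of finite perimeter, let $P(E)$ be its perimeter in the interior of $N$, and let $E\cap\Sigma$ denote its trace. The \emph{least enclosing area} is
\[
\A=\inf_E\big(P(E)+|\Sigma\setminus E|\big)\leq|\Sigma| ,
\]
and $\Sigma$ is \emph{outer-minimizing} if $\A=|\Sigma|$. We prove the following theorems.

\begin{thm}\label{thm:M1}
For a metric $\gamma$ on $\Sigma$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\lambda_1(\gamma)\geq0$.
\item[(b)] For every smooth $H>0$ on $\Sigma$ and every smooth $\bar R$ on $N$ satisfying \eqref{decay}, there is an asymptotically flat metric $\bar g=u^2dt^2+\gamma_t$ on $N$ with finite ADM mass, scalar curvature $\bar R$ and Bartnik data $(\gamma,H)$, in which all spheres $\{t\}\times\Sigma$ have positive mean curvature.
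\item[(c)] For every $\epsilon>0$ there is an asymptotically flat metric on $N$ with $\bar R\geq0$, boundary metric $\gamma$ and $H\leq\epsilon$ that has no horizon.
\item[(d)] For every $\epsilon>0$ there is an asymptotically flat metric on $N$ with $\bar R\geq0$, boundary metric $\gamma$ and $H\leq\epsilon$ in which $\Sigma$ is outer-minimizing.
\end{enumerate}
\end{thm}

In (b) the foliation is chosen to suit the data. This part combines the parabolic method with the paths of metrics of \cite{MS15}, and what it adds to \cite{CH26} is that $\bar R$ is prescribed. The main work is in the converse, where no foliation or ansatz is assumed.

\begin{thm}\label{thm:M2}
Suppose $\lambda_1(\gamma)<0$. There is $\epsilon>0$, depending only on $\gamma$, with the following property. Every asymptotically flat metric on $N$ with $\bar R\geq0$, boundary metric $\gamma$ and $H\leq\epsilon$ contains a horizon of area $\A$, and $\A\leq|\Sigma|-\epsilon$.
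\end{thm}

\begin{thm}\label{thm:M3}
There is a Riemannian 3-ball $\Omega$ with nonnegative scalar curvature and no closed minimal surfaces, whose boundary data $(\gamma,H)$ have $H$ equal to a positive constant, such that:
\begin{enumerate}
\item[(i)] every asymptotically flat metric on $N$ with $\bar R\geq0$, boundary metric $\gamma$ and boundary mean curvature at most $H$ has a horizon, and its boundary is not outer-minimizing;
\item[(ii)] $\Omega$ does not embed isometrically in any complete asymptotically flat 3-manifold with nonnegative scalar curvature and no closed minimal surfaces;
\item[(iii)] no asymptotically flat static vacuum metric on $N$ with positive potential has the data $(\gamma,H)$.
\end{enumerate}
Thus the extension conjecture and the static extension conjecture are false.
\end{thm}

We do not determine the best $\epsilon$ in Theorem \ref{thm:M2}, nor whether all data have an extension with $\bar R\geq0$ when horizons are allowed.

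For $H\equiv0$, the existence of a horizon in Theorem \ref{thm:M2} follows from the second variation formula, since $\Sigma$ is then unstable. The difficulty for $H>0$ is that $\epsilon$ is fixed before $\bar g$, and we have no control of $\bar g$ in any neighborhood of $\Sigma$. We prove two estimates whose constants depend only on $\gamma$. The first says that $\A$ is smaller than $|\Sigma|$ by a definite amount. It uses the level set method of Stern \cite{Ste22}, for an equation of the type introduced by Hirsch, Kazaras and Khuri \cite{HKK22}. The second says that if a least-area enclosing surface touches $\Sigma$, even at one point, then $\A\geq|\Sigma|-C\epsilon$. It uses capillary surfaces, following their use in scalar curvature geometry in \cite{Gro19,Li20,Lon21,Wu24}, and a differential inequality modelled on those for isoperimetric profiles \cite{BP86,Bra97}.

The paper is organized as follows. Section 2 contains the curvature formulas. In Section 3 we prove that (a) implies (b). The first estimate is proved in Section 4. In Section 5 we prove the second and deduce Theorems \ref{thm:M2} and \ref{thm:M1}. The ball of Theorem \ref{thm:M3} is constructed in Section 6.

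\section{Curvature calculations}

Let $\bar g=u^2dt^2+\gamma_t$, and let $A$, $H$, $K$ and $\Delta$ refer to the leaves. The Gauss equation and the variation formula for $H$ give
\[
\bar R=-\frac2u\,\partial_tH-\frac2u\Delta u-|A|^2-H^2+2K .
\]
We need two special cases. If $\bar g=u^2dr^2+r^2g(r)$ and the area form of $g(r)$ is independent of $r$, then $H=2/(ru)$ and, as in \cite{Lin12},
\begin{equation}\label{eq:u}
r\,\partial_ru=\frac12u^2(\Delta u-Ku)+\Big(\frac12+\frac{r^2}{4}|M|^2\Big)u+\frac{r^2}{4}\bar Ru^3,
\end{equation}
where $M=\frac12\partial_rg$, and $\Delta$, $K$ now refer to $g(r)$. If $ds^2+\gamma_s$ is flat and its leaves have mean curvature $H_s$, then the leaves of $u^2ds^2+\gamma_s$ have mean curvature $H_s/u$, and
\begin{equation}\label{eq:flat}
\bar R=2u^{-3}H_s\,\partial_su-2u^{-1}\Delta u+2(1-u^{-2})K .
\end{equation}

Next, let $F$ be a smooth positive function on an interval with $F'\geq0$ and $F''\leq0$. Put $k=F'$ and $G=FF'$. On a Riemannian 3-manifold consider the equation
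\begin{equation}\label{eq:v}
\Delta v=k(v)|\nabla v| .
\end{equation}
For a solution $v$ we write
\[
f=|\nabla v|,\qquad n=\frac{\nabla v}{f},\qquad z=\frac{f}{F(v)},\qquad B=\nabla^2v-k(v)f\,n\otimes n ,
\]
with $B=\nabla^2v$ at critical points. The argument $v$ of $F$, $k$ and $G$ will often be omitted.

\begin{lem}\label{lem:bochner}
Let $K_v$ be the Gauss curvature of the level sets of $v$. Where $f>0$,
\begin{equation}\label{bochner}
\Delta f-\dv(k\log z\,\nabla v)\geq\frac{|B|^2}{2f}+\Big(\frac12\bar R-K_v+G'\Big)f .
\end{equation}
\end{lem}

\begin{proof}
Write $f_n=\langle\nabla f,n\rangle=\nabla^2v(n,n)$. Bochner's formula reads
\begin{equation}\label{bochner0}
f\Delta f=|\nabla^2v|^2-|\nabla f|^2+f^2\Ric(n,n)+kff_n+k'f^3 .
\end{equation}
For the level sets we have $2\Ric(n,n)=\bar R-2K_v+H^2-|A|^2$, with
\[
f^2H^2=(kf-f_n)^2,\qquad f^2|A|^2=|\nabla^2v|^2-2|\nabla f|^2+f_n^2 .
\]
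Since $|B|^2=|\nabla^2v|^2-2kff_n+k^2f^2$, substitution gives
\[
\Delta f=\frac{|B|^2}{2f}+\Big(\frac12\bar R-K_v\Big)f+kf_n+k'f^2 .
\]
On the other hand $\dv(k\log z\,\nabla v)=(k'f^2+k^2f)\log z+kf_n-k^2fz$, so
\[
kf_n+k'f^2-\dv(k\log z\,\nabla v)=\big(k^2(z-\log z)+k'F\,z(1-\log z)\big)f .
\]
Now $z-\log z\geq1$, $z(1-\log z)\leq1$ and $k'\leq0$. Hence the right side is at least $(k^2+k'F)f=G'f$.
\end{proof}

Finally, let $W\subset N$ be a compact region with smooth boundary $\Sigma\sqcup S$. For $E\subset W$ let $P_W(E)$ be the perimeter in the interior of $W$. For $0\leq a\leq\frac12$ set
\[
\E_a(E)=P_W(E)+a\,|E\cap\Sigma|-\tfrac12|E\cap S| .
\]
Since both boundary coefficients lie in $(-1,1)$, the functional $\E_a$ has a minimizer. We use the regularity theorem for minimizers of the capillary functional in dimension three \cite{Tay77,CEL24}. For any minimizer $E$, the closure $D$ of its interior boundary is a smooth compact properly embedded minimal surface, possibly empty. It meets $\partial W$ at an angle $\theta$, with $\cos\theta=-a$ on $\Sigma$ and $\cos\theta=\frac12$ on $S$. In particular $E\cap\Sigma$ is a smooth domain bounded by $D\cap\Sigma$.

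\begin{lem}\label{lem:second}
Suppose that $\bar R\geq0$, that $H\leq\epsilon$ on $\Sigma$ for some $\epsilon>0$, and that $S$ has nonnegative mean curvature for the normal pointing out of $W$. Let $E$ minimize $\E_a$, let $D_i$ be the components of $D$, and let $\ell_i$ be the length of $D_i\cap\Sigma$. For any constants $\xi_i\geq0$ there is a smooth variation $E_t$ of $E$ such that, at $t=0$,
\[
\frac{d}{dt}|E_t\cap\Sigma|\geq\sum_i\xi_i\ell_i,\qquad
\frac{d^2}{dt^2}\E_a(E_t)\leq\sum_i\xi_i^2\big(2\pi\chi(D_i)+2\epsilon\ell_i\big).
\]
\end{lem}

\begin{proof}
Flow by a vector field tangent to $\partial W$ whose component along the outer normal $\nu$ of $E$ is $\xi_i$ on $D_i$. The first derivative of $|E_t\cap\Sigma|$ is $\sum\xi_i\ell_i/\sin\theta$. By the second variation formula for capillary surfaces \cite{RS97,Li20},
\[
\frac{d^2}{dt^2}\E_a(E_t)=-\sum_i\xi_i^2\Big(\int_{D_i}\big(|A|^2+\Ric(\nu,\nu)\big)+\int_{\partial D_i}\Big(\frac{H_{\partial W}}{\sin\theta}-\kappa_g\Big)\Big).
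\]
Here $\kappa_g$ is the geodesic curvature of $\partial D_i$ in $D_i$, and $H_{\partial W}$ is the outward mean curvature of $\partial W$. We have $H_{\partial W}\geq0$ on $S$, $H_{\partial W}=-H\geq-\epsilon$ on $\Sigma$, and $\sin\theta\geq\frac12$. Also $|A|^2+\Ric(\nu,\nu)=\frac12(\bar R+|A|^2)-K_D\geq-K_D$. The Gauss--Bonnet theorem gives the claim.
\end{proof}

\section{Existence}

In this section $\lambda_1(\gamma)\geq0$. After scaling we may assume $|\Sigma|=4\pi$. We solve \eqref{eq:u} until the leaves become round, and then apply the following result of Bartnik \cite{Bar93}, in the form of the round case of \cite[Theorem 3]{Lin12}.

\begin{prop}\label{prop:round}
Let $g(r)\equiv\sigma$ be the unit round metric, let $\bar R$ satisfy \eqref{decay}, and let $K_0$ be given by \eqref{K0}. For any smooth $\varphi>0$ with $K_0\varphi^2<1$, equation \eqref{eq:u} has a unique positive solution on $[1,\infty)\times\Sigma$ with $u(1,\cdot)=\varphi$. The metric $u^2dr^2+r^2\sigma$ has finite ADM mass and satisfies $|\bar g_{ab}-\delta_{ab}|+r|\partial\bar g_{ab}|\leq C/r$.
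\end{prop}

We recall the path of metrics of \cite{MS15}; see also \cite{CM20}. Write $\gamma=e^{2\omega}\sigma$. The quadratic form of $-\Delta+K$ for the metric $e^{2\tau\omega}\sigma$ is
\[
\int_\Sigma\big(|\nabla\phi|_\sigma^2+(1-\tau\Delta_\sigma\omega)\phi^2\big)d\sigma .
\]
It is affine in $\tau$, hence nonnegative for $0\leq\tau\leq1$, and it is unchanged when the metric is scaled. Normalize the areas and pull back by the diffeomorphisms given by Moser's argument. This gives a smooth family $g(r)$, $r\geq1$, with fixed area form, such that $g(1)=\gamma$, $\lambda_1(g(r))\geq0$, and $g(r)$ is a fixed round metric for $r\geq\frac32$. Let $\psi(r,\cdot)>0$ be the first eigenfunction of $g(r)$ with $\int\psi^2=4\pi$. It is smooth in $r$, and $\Delta\psi\leq K\psi$.

\begin{prop}\label{prop:small}
For every smooth $H>0$ there is $\beta>0$ with the following property. If $\bar R$ is smooth, satisfies \eqref{decay}, and $\int_1^\infty r^2|\bar R|^*dr\leq\beta$, then \eqref{eq:u} has a smooth positive solution for all $r\geq1$ with $u(1,\cdot)=2/H$. The metric $u^2dr^2+r^2g(r)$ is asymptotically flat with finite ADM mass.
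\end{prop}

\begin{proof}
We first work on $[1,2]$. Let $y(r)=(u/\psi)^*$. At a point where the maximum is attained, $\Delta u\leq y\Delta\psi\leq Ku$. So \eqref{eq:u} gives $y'\leq Cy+C|\bar R|^*y^3$ almost everywhere, with $C$ depending only on the path. Hence
\[
y(r)^{-2}\geq e^{-2C}y(1)^{-2}-2C\beta .
\]
For small $\beta$ this gives $u\leq C_1$, with $C_1$ depending only on the path and on $H$. At a spatial minimum of $u$ we have $\partial_ru\geq-C'u^3$ for some constant $C'$, so $u$ is also bounded below by a positive constant. The equation is therefore uniformly parabolic. By the H\"older and Schauder estimates \cite{LSU68}, the short-time solution extends smoothly to $[1,2]$.

For $r\geq2$ we apply Proposition \ref{prop:round} in the variable $r/2$, with the metric divided by $4$. In this problem $K_0\leq\frac14\int_2^\infty r^2|\bar R|^*dr\leq\beta/4$. So the proposition applies once $\beta C_1^2<4$. The resulting solution is smooth by parabolic regularity.
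\end{proof}

\begin{thm}\label{thm:existence}
In Theorem \ref{thm:M1}, (a) implies (b).
\end{thm}

\begin{proof}
Let $\beta$ be given by Proposition \ref{prop:small}. Choose $T$ with $\int_T^\infty t^2|\bar R|^*dt\leq\beta/2$. Choose a diffeomorphism $r=\rho(t)$ of $[1,\infty)$ such that $0<\rho'\leq1$, $\rho'=1$ for $t\geq T+1$, and $\rho'$ is so small on $[1,T]$ that $\int_1^T\rho'\,t^2|\bar R|^*dt\leq\beta/2$. Put $\tilde R(r,x)=\bar R(\rho^{-1}(r),x)$. Since $\rho(t)\leq t$,
\[
\int_1^\infty r^2|\tilde R|^*dr=\int_1^\infty\rho^2\rho'|\bar R|^*dt\leq\beta .
\]
Since $\rho$ is eventually a translation, $\tilde R$ satisfies \eqref{decay}. Apply Proposition \ref{prop:small} to $\tilde R$ and pull the metric back by $\rho$. The result has scalar curvature $\bar R$. Its leaves have mean curvature $2/(ru)>0$, which equals $H$ on the boundary.
\end{proof}

\section{The least enclosing area}

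We first integrate \eqref{bochner}. Let $X$ be a Riemannian manifold diffeomorphic to $[0,1]\times\Sigma$, with boundary spheres $\Sigma_-$ and $\Sigma_+$. Let $H_\pm$ be their mean curvatures for the normals pointing from $\Sigma_-$ toward $\Sigma_+$. Let $0<t_0<1$, and let $F$, $k$, $G$ be as in Section 2 on the interval $[t_0,1]$.

\begin{lem}\label{lem:integral}
Equation \eqref{eq:v} has a solution $t_0\leq v\leq1$, belonging to $W^{3,p}(X)$ for all $p<\infty$, with $v=1$ on $\Sigma_-$ and $v=t_0$ on $\Sigma_+$. It satisfies $f>0$ on $\partial X$, and
\begin{multline*}
\int_{\{f>0\}}\Big(\frac{|B|^2}{2f}+\frac12\bar Rf+G'(v)f\Big)\leq4\pi+\int_{\Sigma_-}\big(H_-f+G(1)z(1-\log z)\big)\\
-\int_{\Sigma_+}\big(H_+f+G(t_0)z(1-\log z)\big).
\end{multline*}
\end{lem}

\begin{proof}
Extend $k$ to a bounded smooth function on $\mathbb R$. A solution of $\Delta v=\tau k(v)|\nabla v|$, $0\leq\tau\leq1$, solves a linear equation with bounded drift and no zeroth order term. With the given boundary values, the maximum principle gives $t_0\leq v\leq1$. The $W^{2,p}$ estimate and interpolation then bound $v$ in $W^{2,p}$, and the Leray--Schauder theorem gives a solution for $\tau=1$. The right side of \eqref{eq:v} lies in $W^{1,p}$, so $v\in W^{3,p}\subset C^2$. Moreover $v$ is smooth where $f>0$, and Hopf's lemma gives $f>0$ on $\partial X$.

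Sard's theorem holds for functions in $W^{3,p}$, $p>3$, on a 3-manifold \cite{DeP01}. Each regular level set $L_t$, $t_0<t<1$, is connected. Otherwise one or two of its components would bound a region in the interior of $X$, and $v$ would be constant there by the maximum principle. Thus $\int_{L_t}K_v\leq4\pi$.

Let $f_\eta=(f^2+\eta^2)^{1/2}$. We have $\Delta f_\eta\geq(f/f_\eta)\Delta f$ on $\{f>0\}$, and $\Delta f_\eta=0$ almost everywhere on $\{f=0\}$. By \eqref{bochner0}, $\Delta f$ is bounded below on $\{f>0\}$. The functions
\[
\dv\Big(k\log\frac{f_\eta}{F}\,\nabla v\Big)=(k'f^2+k^2f)\log\frac{f_\eta}{F}+k\frac{f^2}{f_\eta^2}f_n-k^2fz
\]
are uniformly bounded as $\eta\to0$ and vanish on $\{f=0\}$. The outer normal of $X$ is $n$ on $\Sigma_-$ and $-n$ on $\Sigma_+$. So the divergence theorem and Fatou's lemma give
\[
\int_{\{f>0\}}\big(\Delta f-\dv(k\log z\,\nabla v)\big)\leq\int_{\Sigma_-}(f_n-kf\log z)-\int_{\Sigma_+}(f_n-kf\log z).
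\]
On $\Sigma_\pm$ we have $f_n=kf+H_\pm f$ and $kf=Gz$. The integrand on the left is bounded below, so we may write its integral by the coarea formula. Now use \eqref{bochner} and $\int_{L_t}K_v\leq4\pi$ on each regular level set.
\end{proof}

We apply the lemma after attaching a thin collar inside $\Sigma$. The shape of the collar encodes the first eigenfunction.

\begin{thm}\label{thm:area}
Suppose $\lambda_1(\gamma)<0$. There is $\epsilon_1>0$, depending only on $\gamma$, such that every asymptotically flat metric on $N$ with $\bar R\geq0$, boundary metric $\gamma$ and $H\leq\epsilon_1$ has $\A\leq|\Sigma|-\epsilon_1$.
\end{thm}

\begin{proof}
Let $\phi$ be a first eigenfunction with $0<\phi<1$. Fix $b>0$ so small that
\[
-\kappa:=\int_\Sigma\big((1+b\phi^{-2})|\nabla\phi|^2+K_\gamma\phi^2\big)<0 .
\]
The function $F_1(t)=t/\sqrt{t+b}$ is increasing and concave on $[0,1]$. The function
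\[
G_1=F_1F_1'=\frac12\Big(1-\frac{b^2}{(t+b)^2}\Big)
\]
is increasing and satisfies $0\leq G_1\leq\min(\frac12,t/b)$. Put
\[
w=\int_{\phi^2}^1\frac{dt}{F_1(t)}>0,\qquad\text{so that}\qquad\frac14|\nabla w|^2=(1+b\phi^{-2})|\nabla\phi|^2 .
\]
Let $\delta>0$ be small and assume $H\leq\delta^2$. We take $F=F_1/\delta$, so that $G=G_1/\delta^2$, and $t_0=\delta^3$. In this proof $C$ and the constants in $O(\cdot)$ depend only on $\gamma$, $\phi$ and $b$.

\smallskip
\emph{Step 1: the collar.} Attach to $N$ along $s=0$ the region
\[
\Col=\{(s,x):x\in\Sigma,\ -\delta w(x)\leq s\leq0\}
\]
with the metric $ds^2+e^{\delta^2s}\gamma$. Its scalar curvature is $2K_\gamma+O(\delta^3)$, and its volume element is $(1+O(\delta^3))\,ds\,d\mu_\gamma$. Its inner boundary $\Sigma_-=\{s=-\delta w\}$ satisfies
\begin{equation}\label{inner}
|\Sigma_-|=|\Sigma|+\frac{\delta^2}{2}\int_\Sigma|\nabla w|^2+O(\delta^3),\qquad H_-=\delta\Delta_\gamma w+O(\delta^2).
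\end{equation}
Seen from $\Col$, the surface $\Sigma$ has mean curvature $\delta^2\geq H$. By Miao's smoothing of corners \cite[Proposition 3.1]{Mia02}, there are metrics $g_\eta$ on $\Col\cup N$ with the following properties. They agree with the glued metric outside the strip $U_\eta$ of points within distance $\eta$ of $\Sigma$. They converge to it uniformly as $\eta\to0$. Their scalar curvatures $R_\eta$ are bounded below on $U_\eta$ independently of $\eta$. After a further $C^2$ approximation we may take them smooth.

Let $X$ be the region between $\Sigma_-$ and a large coordinate sphere $\Sigma_+=\{|x|=L\}$, with the metric $g_\eta$. Let $v$ be given by Lemma \ref{lem:integral}. It is subharmonic and at most $1$, while $|x|^{-1/2}$ is superharmonic near infinity. Comparing $v-t_0$ with a multiple of $|x|^{-1/2}-L^{-1/2}$ shows that $f\to0$ on $\Sigma_+$ as $L\to\infty$, uniformly in $\eta$. We fix $L$ so that $H_+>0$ and $z\leq1$ on $\Sigma_+$. The integral over $\Sigma_+$ in Lemma \ref{lem:integral} is then nonnegative.

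Below, $o(1)$ refers to $\eta\to0$ with $\bar g$, $\delta$ and $L$ fixed. Caccioppoli's inequality for the bounded nonnegative subharmonic function $v$ bounds $\int f^2$ on a fixed neighborhood of $\Sigma$, uniformly in $\eta$. Hence $\int_{U_\eta}f=o(1)$. With $\Col_\eta=\Col\cap\{s\leq-\eta\}$, the assumption $\bar R\geq0$ gives
\begin{equation}\label{strip}
\int_XR_\eta f\geq\int_{\Col_\eta}R_\eta f-o(1).
\end{equation}

\smallskip
\emph{Step 2: the integral inequality.} Let $L_t$ be a regular level set, $t_0<t<1$. Every point of $\Sigma$ at which $v\leq t$ is the image of a point of $L_t\cap\Col$ under $(s,x)\mapsto(0,x)$. This map multiplies areas by at most $1+C\delta^3$. Using $\{v>t\}\cap N$ in the definition of $\A$, we get $|L_t|\geq(1-C\delta^3-o(1))\A$. Since $G'\geq0$ and $G(t_0)\leq\delta/b$, the coarea formula gives
\begin{equation}\label{levels}
\int_XG'(v)f=\int_{t_0}^1G'(t)|L_t|\,dt\geq G(1)\A-C\delta-o(1).
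\end{equation}
Put $\Psi(z)=1-z(1-\log z)$. Then $\Psi(z)-(\sqrt z-1)^2=2\sqrt z\,\Psi(\sqrt z)\geq0$, and so $|z-1|\leq\delta+2\delta^{-1}\Psi(z)$. Define
\[
\D=\int_{\{f>0\}}\frac{|B|^2}{2f}+G(1)\int_{\Sigma_-}\Psi(z),
\]
which is nonnegative and finite. As $G(1)=G_1(1)\delta^{-2}$,
\begin{equation}\label{z}
\int_{\Sigma_-}|z-1|\leq C\delta(1+\D).
\end{equation}
By \eqref{inner}, $|H_-|\leq C\delta$ and $\int_{\Sigma_-}H_-=O(\delta^2)$. Therefore
\[
\int_{\Sigma_-}H_-f=F(1)\int_{\Sigma_-}H_-z\leq C\delta(1+\D).
\]
Insert this and \eqref{inner}--\eqref{levels} in Lemma \ref{lem:integral}. Since $G(1)\leq\frac12\delta^{-2}$, we obtain
\begin{equation}\label{main}
\D\leq\frac{|\Sigma|-\A}{2\delta^2}+\frac14\int_\Sigma|\nabla w|^2+4\pi-\frac12\int_{\Col_\eta}R_\eta f+C\delta(1+\D)+o(1).
\end{equation}

\smallskip
\emph{Step 3: the solution in the collar.} On $\Col_\eta$ let $Z=\nabla v+F(v)\partial_s$. Note that $|f-F(v)|\leq|Z|$. Since $\nabla_{\partial_s}\partial_s=0$, where $f>0$ we have
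\[
\nabla_{\partial_s}Z=B(\partial_s,\cdot)+k\,\partial_sv\,(n+\partial_s).
\]
Also $|\partial_sv|\,|n+\partial_s|\leq|\nabla v+f\partial_s|\leq2|Z|$. Hence $|\nabla_{\partial_s}Z|\leq|B|+2k|Z|$, and this is clear at critical points too. We have $k\leq C/\delta$, and the segments $x=\mathrm{const}$ have length at most $C\delta$. On $\Sigma_-$,
\[
|Z|\leq|f-F(1)|+F(1)|n+\partial_s|\leq C\delta^{-1}|z-1|+C .
\]
Let $\zeta(x)$ be the maximum of $|Z|$ on the segment of $\Col_\eta$ over $x$. Gronwall's inequality gives
\begin{equation}\label{zeta}
\zeta(x)\leq C\Big(\delta^{-1}\big|z(-\delta w(x),x)-1\big|+1+\int_{-\delta w(x)}^{-\eta}|B|\,ds\Big).
\end{equation}

Define $V$ on $\Col$ by $\partial_sV=-F(V)$ and $V=1$ on $\Sigma_-$. By the choice of $w$, we have $V(0,x)=\phi(x)^2$. Thus
\begin{equation}\label{V}
\int_{-\delta w(x)}^0F(V)\,ds=1-\phi(x)^2 .
\end{equation}
Since $|\partial_s(v-V)|\leq|Z|+C\delta^{-1}|v-V|$, we get $|v-V|\leq C\delta\zeta$, and then $|f-F(V)|\leq C\zeta$. Let $I=\int_{\Col_\eta}|f-F(V)|$. By \eqref{zeta} and \eqref{z},
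\[
I\leq C\delta\int_\Sigma\zeta\leq C\delta(1+\D)+C\delta\int_{\Col_\eta}|B| .
\]
As $B=0$ almost everywhere on $\{f=0\}$,
\[
\int_{\Col_\eta}|B|\leq\D+\frac12\int_{\Col_\eta}f\leq\D+C+I .
\]
So $I\leq C\delta(1+\D)$ when $\delta$ is small. With \eqref{V} and the Gauss--Bonnet theorem, this yields
\[
\frac12\int_{\Col_\eta}R_\eta f\geq4\pi-\int_\Sigma K_\gamma\phi^2-C\delta(1+\D)-o(1).
\]

Substituting in \eqref{main}, we arrive at
\[
\D\leq\frac{|\Sigma|-\A}{2\delta^2}-\kappa+C\delta(1+\D)+o(1).
\]
Fix $\delta$, depending only on $\gamma$, with $C\delta\leq\min(1,\kappa/2)$. The terms in $\D$ can then be dropped, and $\eta\to0$ gives $|\Sigma|-\A\geq\kappa\delta^2$. Take $\epsilon_1=\delta^2\min(1,\kappa)$.
\end{proof}

\section{Horizons}

Theorem \ref{thm:area} does not yet give a horizon, because a least-area enclosing surface may touch $\Sigma$. In this section we show that touching forces $\A$ to be close to $|\Sigma|$. Throughout, $\gamma$ is an arbitrary metric on $\Sigma$, and $\bar g$ is asymptotically flat with $\bar R\geq0$ and boundary metric $\gamma$. The positive constants $c$ and $C$ depend only on $\gamma$.

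We use the isoperimetric inequality of $(\Sigma,\gamma)$ in the following form. If a domain $O\subset\Sigma$ is bounded by disjoint Jordan curves of lengths $l_j$, then
\begin{equation}\label{iso}
\min(|O|,|\Sigma\setminus O|)\leq C\sum_jl_j\min(l_j,1).
\end{equation}
Indeed, the $j$th curve bounds a disc of area at most $C\min(l_j^2,1)$, and either $O$ or its complement is contained in the union of these discs.

\begin{lem}\label{lem:thin}
Suppose $H\leq\epsilon$, where $0<\epsilon<\frac14$. Let $W\subset N$ be a compact region with smooth boundary $\Sigma\sqcup S$, such that $N\setminus W$ is connected and $S$ has nonnegative outward mean curvature. Put $e=|S|-\A\geq0$ and $a_0=\frac12-\epsilon$. If $\E_{a_0}(E_0)<-e$ for some $E_0\subset W$, then $\A\geq|\Sigma|-C\epsilon$.
\end{lem}

\begin{proof}
We may assume that $\epsilon$ is small in terms of $\gamma$, since otherwise the claim holds with a large $C$. For $0\leq a\leq a_0$ let $\Phi(a)=\min\E_a$. Then $\Phi$ is concave and Lipschitz, and $\Phi(a)\leq\Phi(a_0)<-e$. For each $a$ choose a minimizer $E$, with interior boundary $D$, and put
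\[
m(a)=|E\cap\Sigma|,\qquad\mu(a)=\min\big(m(a),|\Sigma|-m(a)\big).
\]
Since $\Phi(a')\leq\Phi(a)+(a'-a)m(a)$, the function $m$ is nonincreasing and $m=\Phi'$ almost everywhere. Our aim is to show that $m(a)$ is close to $|\Sigma|$ for some $a$ close to $\frac12$.

\smallskip
\emph{Step 1: comparison.} Using $W\setminus E$ in the definition of $\A$ gives $|E\cap S|\leq m+|D|+e$. Hence
\[
-e>\Phi(a)\geq\tfrac12|D|-(\tfrac12-a)m-\tfrac12e,
\]
and so
\begin{equation}\label{D}
|D|<(1-2a)\,m(a).
\end{equation}
In particular $m>0$. Also $\Phi(0)\geq-\frac12|S|=-\frac12(\A+e)$. Therefore
\begin{equation}\label{Am}
\A\geq2\big(\Phi(a)-\Phi(0)\big)=2\int_0^am\geq2a\,m(a).
\end{equation}

\smallskip
\emph{Step 2: differential inequalities.} At almost every $a$, the function $\Phi$ has a second order Taylor expansion with $\Phi'=m$ and $\Phi''=m'$. At such a point let $E_t$ be a variation as in Lemma \ref{lem:second}. Let $J$ be the first derivative of $|E_t\cap\Sigma|$, and let $Q>0$ be an upper bound for the second derivative of $\E_a(E_t)$. For $t=-hJ/Q$ and $h\to0$,
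\[
\Phi(a+h)\leq\E_a(E_t)+h|E_t\cap\Sigma|\leq\Phi(a)+hm-\frac{J^2}{2Q}h^2+o(h^2).
\]
Thus $-m'(a)\geq J^2/Q$. We make two choices of the constants $\xi_i$.

First let $\xi_i=\min(\ell_i,1)$ and $T=\sum\xi_i\ell_i$. Components that meet $\Sigma$ have $\chi\leq1$. So, if $T>0$, we have $J\geq T$ and may take $Q=(2\pi+2)T$. By \eqref{iso}, $\mu\leq CT$. Hence
\begin{equation}\label{ode1}
-m'\geq c\mu\quad\text{almost everywhere.}
\end{equation}

Second, let $\ell(a)$ be the sum of the $\ell_i$ over the components $D_i$ that meet $\Sigma$ and are not discs. These have $\chi\leq0$. Take $\xi_i=1$ on them and $\xi_i=0$ on the rest. If $\ell>0$, then $J\geq\ell$ and we may take $Q=2\epsilon\ell$. Hence
\begin{equation}\label{ode2}
-m'\geq\frac{\ell}{2\epsilon}\quad\text{almost everywhere.}
\end{equation}

Let $\frac14\leq a\leq a_0$. Either $m(\frac18)\geq m(a)+\frac12\mu(a)$, or $\mu\geq\frac12\mu(a)$ on $[\frac18,a]$ and we can integrate \eqref{ode1}. In both cases $m\geq m(a)+c\mu(a)$ on $[0,\frac18]$. So \eqref{Am} improves to
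\begin{equation}\label{Am2}
\A\geq2a\,m(a)+c\mu(a),\qquad\tfrac14\leq a\leq a_0 .
\end{equation}

\smallskip
\emph{Step 3: the discs.} We claim that
\begin{equation}\label{discs}
\min\big(m,\ \A-m-|D|\big)\leq C\ell^2 .
\end{equation}
Let $D_i$ be a component of $D$ that is a disc with boundary on $\Sigma$. Since $N$ is simply connected, $N\setminus D_i$ has two components. Exactly one of them, $Y_i$, is bounded. The closure of $N\setminus W$ is connected, unbounded and disjoint from $D_i$, so $\overline{Y_i}\subset W\setminus S$. Any two of the sets $Y_i$ are nested or disjoint. Let $Y$ be the union of the closures of the maximal ones; it is empty if there are no such discs.

If $Y_i$ is maximal, then along $D_i$ the set $E$ lies on the side opposite to $Y_i$. Otherwise $E\setminus Y_i$ would have smaller perimeter, no larger trace on $\Sigma$, and the same trace on $S$, contradicting minimality. It follows that the domain $O=(E\cup Y)\cap\Sigma$ is bounded only by curves of components of $D$ that are not discs. By \eqref{iso}, $\min(|O|,|\Sigma\setminus O|)\leq C\ell^2$. Clearly $|O|\geq m$. Using $Y$ in the definition of $\A$ gives $\A\leq|D|+|\Sigma\setminus Y|$, so
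\[
|\Sigma\setminus O|\geq|\Sigma\setminus Y|-m\geq\A-|D|-m .
\]
This proves \eqref{discs}. Combining it with \eqref{D} and \eqref{Am2}, we find a constant $c_1\in(0,1)$ such that
\begin{equation}\label{ell}
C\ell^2\geq c_1\mu-2(1-2a)m,\qquad\tfrac14\leq a\leq a_0 .
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Let $\Lambda$ be a constant, to be chosen in terms of $\gamma$, and let $a_1=a_0-\Lambda\epsilon$. We may assume $a_1\geq\frac14$ and $8(\Lambda+1)\epsilon\leq c_1$. Suppose that
\begin{equation}\label{contra}
|\Sigma|-m(a_1)\geq8c_1^{-1}(\Lambda+1)|\Sigma|\,\epsilon .
\end{equation}
On $[a_1,a_0]$ we have $1-2a\leq2(\Lambda+1)\epsilon$ and $0<m\leq m(a_1)$. Hence $c_1\mu\geq4(1-2a)m$ there, whether $\mu=m$ or $\mu=|\Sigma|-m$. By \eqref{ell} and \eqref{ode2},
\[
-m'\geq c\sqrt\mu/\epsilon\quad\text{almost everywhere on }[a_1,a_0],
\]
with $c$ independent of $\Lambda$. Since $m$ is monotone with values in $(0,|\Sigma|)$,
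\[
c\Lambda\leq\int_{a_1}^{a_0}\frac{-m'}{\sqrt\mu}\,da\leq\int_0^{|\Sigma|}\frac{dx}{\sqrt{\min(x,|\Sigma|-x)}}=2\sqrt{2|\Sigma|}.
\]
Choose $\Lambda$ so that this is false. Then \eqref{contra} fails, and \eqref{Am} gives $\A\geq2a_1m(a_1)\geq|\Sigma|-C\epsilon$.
\end{proof}

\begin{thm}\label{thm:touch}
There is a constant $C_0$, depending only on $\gamma$, with the following property. If $0<\epsilon<\frac14$, $H<\epsilon$ and $\A<|\Sigma|-C_0\epsilon$, then $(N,\bar g)$ contains a horizon of area $\A$.
\end{thm}

\begin{proof}
Let $C_0$ be the constant of Lemma \ref{lem:thin}. For small $\eta>0$ choose a smooth function $0\leq h_\eta\leq\epsilon$ that equals $\epsilon$ near $\Sigma$ and is supported within distance $\eta$ of $\Sigma$. Minimize
\[
P(E)+|\Sigma\setminus E|-\int_Eh_\eta
\]
over bounded sets $E$. The parallel surfaces near $\Sigma$ have mean curvature less than $h_\eta$, and the large coordinate spheres are mean convex. With these as barriers, there is a minimizer $W_\eta$ that contains a neighborhood of $\Sigma$ and lies in a compact set independent of $\eta$. Its outer boundary $S_\eta$ is smooth and embedded, with mean curvature $h_\eta\geq0$, and
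\[
0\leq e_\eta:=|S_\eta|-\A\leq\int_Nh_\eta\to0 .
\]
The set $N\setminus W_\eta$ is connected, since filling in a bounded component would lower the functional.

Suppose first that the distance from $S_\eta$ to $\Sigma$ stays above a positive constant as $\eta\to0$. For small $\eta$, the surfaces $S_\eta$ are then minimal. Each $W_\eta$ contains the supports of all the $h_{\eta'}$ with $\eta'$ small, so by comparison these surfaces all have the same area. This area is $\A$, and we are done.

Otherwise there are a sequence $\eta\to0$ and points of $S_\eta$ converging to some $p\in\Sigma$. Attach a ball $U$ to $N$ and extend $\bar g$ smoothly over it. For any bounded set $E$ in $N\cup U$, with $P$ now the full perimeter,
\[
P(E\cup U)\leq P(E)+P(U)-P(E\cap U)\leq P(E)+\Lambda_0\operatorname{vol}(U\setminus E).
\]
Here $\Lambda_0$ bounds the divergence of an extension of the unit normal of $\partial U$ of length at most one. It follows that the sets $W_\eta\cup U$ are $(\Lambda_0+\epsilon)$-minimizers of perimeter. We use the compactness and regularity theory for such sets; see \cite[Part III]{Mag12}. In dimension three it shows that a subsequence of the $S_\eta$ converges in $C^1$, with multiplicity one, to an embedded $C^1$ surface $S_0$. Since $p\in S_0\subset N$, the surface $S_0$ is tangent to $\Sigma$ at $p$.

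Given $\tau>0$, we can therefore find $r\in(0,\tau)$ with the following property. For all small $\eta$ in the subsequence, $S_\eta$ contains a normal graph of height at most $\tau r$ over the geodesic disc $B_r(p)\subset\Sigma$, and the region $E_0$ under this graph lies in $W_\eta$. With $C'$ depending on $\bar g$ but not on $\tau$ or $\eta$,
\[
P_{W_\eta}(E_0)\leq C'\tau|B_r(p)|,\qquad|E_0\cap S_\eta|\geq(1-C'\tau)|B_r(p)| .
\]
For small $\tau$ this gives $\E_{a_0}(E_0)\leq-\frac12\epsilon|B_r(p)|$. With $\tau$ and $r$ fixed, the right side is less than $-e_\eta$ for small $\eta$. Lemma \ref{lem:thin} now gives $\A\geq|\Sigma|-C_0\epsilon$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:M2}]
Choose $0<\epsilon<\min(\epsilon_1,\frac18)$ with $2C_0\epsilon<\epsilon_1$, and let $H\leq\epsilon$. Theorem \ref{thm:area} gives $\A\leq|\Sigma|-\epsilon_1<|\Sigma|-2C_0\epsilon$. Now apply Theorem \ref{thm:touch} with $2\epsilon$ in place of $\epsilon$.
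\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:M1}]
By Theorem \ref{thm:existence}, (a) implies (b). Assume (b), and apply it with $\bar R=0$ and $H=\epsilon$. By the maximum principle the resulting metric has no closed minimal surface. The unit normal field of the foliation has positive divergence, so $\Sigma$ is outer-minimizing by the divergence theorem. Thus (b) implies (c) and (d). Each of (c) and (d) implies (a) by Theorem \ref{thm:M2}.
\end{proof}

\section{Bartnik's conjectures}

We start from a Euclidean dumbbell and lower its boundary mean curvature in a thin layer.

\begin{lem}\label{lem:dumbbell}
For small $\beta>0$, the set
\[
\Omega=\{x\in\mathbb R^3:\ x_1^2+x_2^2-\tfrac12x_3^2+\beta x_3^4\leq1\}
\]
is a smooth ball whose boundary has mean curvature $H_0>0$ and induced metric $\gamma$ with $\lambda_1(\gamma)<0$.
\end{lem}

\begin{proof}
The critical values of the defining function are nonpositive, and $\Omega$ is a solid of revolution over an interval. So it is a smooth ball. The Hessian of the defining function has eigenvalues $2$, $2$ and $-1+12\beta x_3^2$. The sum of any two is positive, so $H_0>0$.

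As $\beta\to0$, the boundary converges smoothly on compact sets to the hyperboloid $x_1^2+x_2^2-\frac12x_3^2=1$. The hyperboloid has $K<0$ and quadratic area growth. A logarithmic cutoff therefore gives a compactly supported $\phi$ on it with $\int(|\nabla\phi|^2+K\phi^2)<0$. This inequality persists on $\partial\Omega$ for small $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:M3}]
Take $\Omega$, $\gamma$ and $H_0$ from Lemma \ref{lem:dumbbell}. Let $\epsilon$ be as in Theorem \ref{thm:M2}, decreased so that $\epsilon<\min H_0$. Near $\partial\Omega$ write the Euclidean metric as $ds^2+\gamma_s$, $-\delta\leq s\leq0$, with $s=0$ on the boundary. For small $\delta$ the leaves are strictly mean convex. On this layer replace the metric by $u^2ds^2+\gamma_s$, where
\[
u=1+q(s)\Big(\frac{H_0}{\epsilon}-1\Big),\qquad q(s)=\exp\Big(\frac1\delta-\frac1{s+\delta}\Big).
\]
The new metric on $\Omega$ is smooth, and its boundary data are $(\gamma,\epsilon)$. Since $q'\geq\delta^{-2}q$, formula \eqref{eq:flat} shows that its scalar curvature in the layer is at least $(c\delta^{-2}-C)q$, with $c,C>0$ independent of $\delta$. This is nonnegative for small $\delta$. The leaves remain strictly mean convex, so a closed minimal surface cannot enter the layer. Nor can it lie in the remaining Euclidean domain.

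Statement (i) now follows from Theorem \ref{thm:M2}.

For (ii), a complete asymptotically flat 3-manifold with nonnegative scalar curvature and no closed minimal surfaces is diffeomorphic to $\mathbb R^3$ \cite{MSY82}; see \cite[Lemma 4.1]{HI01}. If it contained $\Omega$, the closure of the complement would be diffeomorphic to $N$ by Alexander's theorem. This contradicts (i).

For (iii), a static vacuum metric is scalar flat, so it would contain a horizon by (i). Miao \cite{Mia05} proved that an asymptotically flat static vacuum manifold with nonempty compact minimal boundary is the exterior of a Schwarzschild horizon. Apply this to the exterior of our horizon. The potential, normalized to tend to $1$ at infinity, must then vanish on the horizon. This contradicts its positivity.
\end{proof}

The argument for (iii) applies to every $\gamma$ with $\lambda_1(\gamma)<0$ and every $H\leq\epsilon$. For these metrics it removes the outer-minimizing hypothesis from \cite[Proposition 3.1]{And19}.

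\end{document}
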